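\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\kR}{\mathcal R}
\newcommand{\kC}{\mathcal C}
\newcommand{\kD}{\mathcal D}
\newcommand{\kG}{\mathcal G}
\newcommand{\kP}{\mathcal P}
\newcommand{\kQ}{\mathcal Q}
\newcommand{\kU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{\bf Moderate deviations for the range of a transient random walk and its boundary: exact asymptotics}
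\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact logarithmic asymptotics of the probability that the boundary of the range, or the range itself, of a simple random walk on $\Z^d$, $d\ge3$, falls below its mean by $\zeta_n$. One formula covers every $\zeta_n$ from the scale of the standard deviation to any proper fraction of the mean. It includes dimension four and the window where Gaussian fluctuations and folding compete. We also identify the occupation profile of the folded walk, and the free energy of a related polymer model.
\newline MSC 2020 \emph{subject classifications.} 60F10; 60G50.
\end{abstract}

\section{Introduction}

Let $(S_n)$ be a simple random walk on $\Z^d$, $d\ge3$. Write $\kR_n=\{S_0,\dots,S_n\}$ for its range, and $\partial\kR_n$ for the set of visited sites having an unvisited neighbor. Throughout, $F_n$ stands for either $|\partial\kR_n|$ or $|\kR_n|$, and $\overline{F_n}=F_n-\E[F_n]$. We study the event $\{\overline{F_n}\le-\zeta_n\}$.

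\paragraph{Deviations of the range.}
For $\zeta_n=\varepsilon n$, the rate function was found by van den Berg, Bolthausen and den Hollander \cite{BBH} for the Wiener sausage, and by Phetpradap \cite{Phet} for the walk. Erhard and Poisat \cite{EP} proved uniqueness of the minimizer and a tube property for deviations well below the mean; see also \cite{AS3} for $d=3$.

For $\zeta_n=o(n)$ and $d=3$, Chen \cite[Theorems 8.5.2 and 8.5.3]{Chen} obtained exact asymptotics on both sides of the scale $\sqrt n(\log n)^{3/4}$. For $d\ge5$, Asselah and Schapira \cite{AS4} proved Gaussian asymptotics below $n^{d/(d+2)}$, and found the order $\zeta_n^{1-2/d}$ of the cost above it, leaving a logarithmic window in between. For $d=4$ their bounds differ by a factor $\log(n/\zeta_n)$, whose removal they state as an open problem. Dimension four also appears among the conjectures of \cite[Section 8.7]{Chen}.

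\paragraph{Boundary of the range.}
The boundary is not monotone in time, and less is known about it. Its variance is asymptotically linear when $d\ge4$, and lies between $cn$ and $Cn\log n$ when $d=3$ \cite{AS1}. Our starting point is the paper \cite{AS2} of Asselah and Schapira. They show that a deviation $\varepsilon n$, of at most half the mean, has a cost of order $\varepsilon^{2/3}n^{1/3}$ when $d=3$ and $(\varepsilon n)^{1-2/d}$ when $d\ge5$. When $d=4$ they get the latter order up to a factor $|\log\varepsilon|^{1/2}$. They also show that the conditioned walk spends a long time in a set of small capacity. To our knowledge, no exact lower tail asymptotics were known for the boundary in any regime.

\paragraph{The rate function.}
Let $\{0\}^+$ consist of the origin and its neighbors. By inclusion-exclusion,
\begin{equation}\label{incl}
F_n=\sum_{\emptyset\ne K\subset\{0\}^+}c_K\,|\kR_n-K|,
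\end{equation}
where $c_K=(-1)^{|K|}+\one\{K=\{0\}\}$ for the boundary, and $c_K=\one\{K=\{0\}\}$ for the range. Let $e_K(x)$, $x\in K$, be the probability that the walk started at $x$ never returns to $K$, and let $\kappa_K=\sum_xe_K(x)$ be the capacity of $K$. Set
\[
\nu=\sum_Kc_K\kappa_K,\qquad a=\frac12\sum_Kc_K\kappa_K^2,\qquad h(u)=\sum_Kc_K\big(\kappa_Ku-1+e^{-\kappa_Ku}\big).
\]
Both $\nu$ and $a$ are positive, and $\E[F_n]\sim\nu n$. With $\kD(f)=\frac1{2d}\int_{\R^d}|\nabla f|^2$, define for $0\le\varepsilon<\nu$
\[
I(\varepsilon)=\inf\Big\{\kD(f):\ f\in H^1(\R^d),\ \|f\|_2\le1,\ \int h(f^2)\ge\varepsilon\Big\}.
\]
For $d\ge4$ let $v_n=\sigma_d^2n$, where $\sigma_d^2=\lim\Var(F_n)/n$ is positive by \cite{JP,AS1}. For $d=3$ let $v_n=54\pi^{-2}a^2\,n\log n$.

\paragraph{Results.}

\begin{theorem}\label{main}
Assume $d\ge3$. Then $\Var(F_n)\sim v_n$. For any sequence with $\zeta_n/\sqrt{v_n}\to\infty$ and $\limsup\zeta_n/n<\nu$,
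\[
-\log\pp\big[\overline{F_n}\le-\zeta_n\big]\ \sim\ J_n(\zeta_n):=\min_{0\le s\le\zeta_n}\Big\{\frac{(\zeta_n-s)^2}{2v_n}+n^{1-\frac2d}I\Big(\frac sn\Big)\Big\}.
\]
\end{theorem}

The two terms compete at the scale $\zeta_n^*=\sqrt n(\log n)^{3/4}$ if $d=3$, and $\zeta_n^*=n^{d/(d+2)}$ if $d\ge4$. Let $C_{GN}$ be the best constant in the inequality $\|f\|_4^4\le C_{GN}\|\nabla f\|_2^3\|f\|_2$ on $\R^3$, and set
\[
\chi_3=\tfrac16(aC_{GN})^{-2/3},\qquad \chi_d=\inf\Big\{\kD(f):\ f\in H^1(\R^d),\ \int h(f^2)\ge1\Big\}\quad(d\ge4).
\]

\begin{corollary}\label{regimes}
The constants $\chi_d$ are positive and finite, and
\[
-\log\pp\big[\overline{F_n}\le-\zeta_n\big]\sim
\begin{cases}
\zeta_n^2/(2v_n)&\text{if }\sqrt{v_n}\ll\zeta_n\ll\zeta_n^*,\\
\chi_3\,(\zeta_n^2/n)^{1/3}&\text{if }\zeta_n^*\ll\zeta_n\ll n\text{ and }d=3,\\
\chi_d\,\zeta_n^{1-2/d}&\text{if }\zeta_n^*\ll\zeta_n\ll n\text{ and }d\ge4,\\
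I(\varepsilon)\,n^{1-2/d}&\text{if }\zeta_n\sim\varepsilon n\text{ with }0<\varepsilon<\nu.
\end{cases}
\]
For the range in dimension four, $\chi_4=\pi/(\sqrt3\,\kappa_{\{0\}})$.
\end{corollary}

Next we describe the conditioned walk. Suppose that $\zeta_n\gg\zeta_n^*$ and $\zeta_n/n\to\varepsilon\in[0,\nu)$. The typical density $\rho$ and length $R$ are $(\rho,R)=(\zeta_n/n,(n^2/\zeta_n)^{1/3})$ if $d=3$, and $(\rho,R)=(1,\zeta_n^{1/d})$ if $d\ge4$. Put
\begin{equation}\label{mun}
\mu_n=\frac1{\rho R^d}\sum_{k=0}^n\delta_{S_k/R}.
\end{equation}
Let $h_\varepsilon(u)=\varepsilon^{-2}h(\varepsilon u)$ and $h_0(u)=au^2$. Denote by $\mathcal M$ the set of minimizers of $\kD$ among nonnegative $f\in L^{2d/(d-2)}$ such that
\[
\|f\|_2^2\le1,\ \int h_\varepsilon(f^2)\ge1\quad(d=3),\qquad\qquad\|f\|_2^2\le\frac1\varepsilon,\ \int h(f^2)\ge1\quad(d\ge4),
\]
with $1/0=\infty$. For a signed measure $\mu$, let $\|\mu\|_*$ be the supremum of $|\mu(\varphi)|$ over all $1$-Lipschitz functions $\varphi$ supported in some ball of radius one.

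\begin{theorem}\label{path}
In this setting, assume that $\varepsilon>0$ if $d=4$. Then $\mathcal M\ne\emptyset$ and, conditionally on $\{\overline{F_n}\le-\zeta_n\}$,
\[
\inf_{f\in\mathcal M}\|\mu_n-f^2dx\|_*\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

When $d=3$ and $\varepsilon=0$, the set $\mathcal M$ consists of the translates of a single Gagliardo--Nirenberg ground state, of mass one \cite{W,Kw}. Thus all but a small fraction of the walk then lies in one ball of volume of order $n^2/\zeta_n$.

\begin{remark}
For the range, the first two lines of Corollary \ref{regimes} in $d=3$, its last line, and most of its first line in $d\ge5$ are the known results recalled above. As far as we know, the rest of Theorem \ref{main} is new for the range, and all its deviation estimates are new for the boundary.
\end{remark}

\begin{remark}
We do not treat the case $\zeta_n/n\to\nu$. Theorem \ref{path} also leaves out $d=4$ with $\zeta_n=o(n)$. There the Sobolev inequality is scale invariant and, at least for the range, the leading order of the cost does not select a length scale.
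\end{remark}

\paragraph{Sketch of the approach.}
We cut space into a few dyadic cubes, by a stopping rule of Calder\'on--Zygmund type, so that no cube hides a substantial fold. The cubes have different sizes, which lets us treat all densities at once in $d=4$. In each cube we replace the hitting of a translate of $K$ by killing at a constant rate, in the spirit of the correctors of \cite{CM}. The error is an explicit martingale. This gives
\[
F_n-\nu n\approx-Y-\int h(u),
\]
where $u$ is the occupation density averaged over the cubes, and $Y$ is a sum of small independent terms. Since there are few cubes, a Donsker--Varadhan bound gives the exact cost of $u$. Since $Y$ is even under $S\mapsto-S$, tilting by $Y$ creates no drift, and the two costs add up.

A martingale built from the gradient of Green's function already appears in \cite{AS1}, and a skeleton of the walk in \cite{BBH}. Lemma \ref{occ} is a variant of the extraction arguments of \cite{AS4,AS5}. The expression of rate functions through random interlacements, which underlies $h$, comes from Sznitman \cite{Sz}; see also \cite{CN}.

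\paragraph{Application to the polymer measure.}
The hydrophobic polymer of \cite{AS2} has partition function $Z_n(\beta)=\E[\exp(-\beta n^{-2/d}\,\overline{|\partial\kR_n|})]$. Two critical values $\beta_d^+\le\beta_d^-$ are defined there, from the upper and lower limits of the free energy. They coincide.

\begin{theorem}\label{poly}
For $d\ge3$ and $\beta\ge0$, one has $n^{2/d-1}\log Z_n(\beta)\to\sup_{0\le\varepsilon<\nu}(\beta\varepsilon-I(\varepsilon))$. In particular $\beta_d^+=\beta_d^-=\inf_{0<\varepsilon<\nu}I(\varepsilon)/\varepsilon$.
\end{theorem}

Section \ref{prel} collects preliminary estimates. The upper and lower bounds of Theorem \ref{main} are proved in Sections \ref{up} and \ref{low}, and Theorems \ref{path} and \ref{poly} in Sections \ref{secpath} and \ref{secpoly}.

\section{Preliminaries}\label{prel}

\subsection{Notation and standard estimates}
We write $\jp x=1+|x|$, $A^+=A+\{0\}^+$, and $\ell(A)=|\{k\le n:S_k\in A\}|$. Functions on $\Z^d$ are extended to $\R^d$ as constants on unit cells. The transition operator is $P$, Green's function is $G$, and $|\nabla Z|(y)=\max_{|e|=1}|Z(y+e)-Z(y)|$. The probability to hit $K$ from $y$ is $q_K(y)=G*e_K(y)$.

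Recall that $G(x)=c_d|x|^{2-d}+O(|x|^{-d})$, with $c_3=3/(2\pi)$ \cite[Theorem 4.3.1]{LL}. For a cube $Q$ of side $r$, let $\omega_Q(y)=(1+d(y,Q)/r)^{-d}$. If $\mu$ is supported in $Q^+$, with $|\mu|\le1$ and $\sum\mu=0$, it follows that
\begin{equation}\label{dipole}
|G*\mu|\le Cr^2,\qquad|\nabla G*\mu|\le Cr\,\omega_Q.
\end{equation}
For finite $A$, one has $\|G*\one_A\|_\infty\le C|A|^{2/d}$, and by the Markov property
\begin{equation}\label{khas}
\pp\big[\ell(A)\ge x\|G*\one_A\|_\infty\big]\le2e^{-cx}.
\end{equation}
If a martingale $X$ starting from $0$ satisfies $|X_{k+1}-X_k|\le\xi_k$, with $\xi_k$ known at time $k$, we call $\sum_{k<n}\xi_k^2$ its \emph{size}. Azuma's inequality reads
\begin{equation}\label{azuma}
\pp\big[|X_n|\ge x,\ \text{size}\le v\big]\le2e^{-x^2/(2v)}.
\end{equation}
To an adapted sequence of functions $(Z_k)$ we associate the martingale
\[
\fM_k[Z]=\sum_{i<k}\big(Z_i(S_{i+1})-PZ_i(S_i)\big),
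\]
for which one can take $\xi_i=2|\nabla Z_i|(S_i)$. By telescoping,
\begin{equation}\label{tele}
Z_k(S_k)-Z_0(S_0)=\fM_k[Z]-\sum_{i<k}(1-P)Z_i(S_i)+\sum_{i<k}(Z_{i+1}-Z_i)(S_{i+1}).
\end{equation}

\subsection{On the rate function}

\begin{lemma}\label{lemh}
The function $h(u)/u$ increases from $0$ to $\nu$, with positive derivative on $[0,\infty)$. Consequently $a,\nu>0$, $h$ is strictly superadditive, and
\[
h(u)\asymp\min(u,u^2),\qquad0\le h'(u)\le C\min(1,u),\qquad|h_\varepsilon(u)-h_{\varepsilon'}(u)|\le C|\varepsilon-\varepsilon'|u^3.
\]
\end{lemma}
\begin{proof}
The case of the range is explicit. For the boundary, consider a Poisson process on the nonempty subsets of $\{0\}^+$, with intensity $u\,\mathfrak n$, where
\[
\mathfrak n(A)=\sum_xe_{\{0\}^+}(x)\,\pp_x[\kR_\infty\cap\{0\}^+=A].
\]
Let $\mathcal I_u$ be the union of its points, and $N_u$ the number of those containing $0$. Since $\sum_xe_{\{0\}^+}(x)q_K(x)=\kappa_K$, the set $\mathcal I_u$ meets $K$ with probability $1-e^{-u\kappa_K}$. Thus $\nu u-h(u)=\pp[0\in\mathcal I_u\ne\{0\}^+]$, and Mecke's formula gives
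\[
\nu-\frac{h(u)}u=\sum_{A\ni0}\mathfrak n(A)\,\E\Big[\frac{\one\{A\cup\mathcal I_u\ne\{0\}^+\}}{1+N_u}\Big].
\]
Adding a point never increases the integrand. It strictly decreases it if the process is empty, $A\ne\{0\}^+$, and the added point contains $0$. Hence the derivative in $u$ is negative. The other claims follow from this and the formula for $h$, which shows that $h(u)/u^2$ is Lipschitz.
\end{proof}

\begin{lemma}\label{lemI}
The function $I$ is finite and continuous on $[0,\nu)$, and $I(\varepsilon)/\varepsilon^{1-2/d}$ is nondecreasing. As $\varepsilon\to0$, one has $I(\varepsilon)\sim\chi_3\varepsilon^{2/3}$ if $d=3$, and $I(\varepsilon)\sim\chi_d\varepsilon^{1-2/d}$ if $d\ge4$, with $0<\chi_d<\infty$.
\end{lemma}
\begin{proof}
Monotonicity follows from the dilation $f(\lambda^{1/d}\cdot)$, $\lambda>1$. It divides $\|f\|_2^2$ and $\int h(f^2)$ by $\lambda$, and $\kD(f)$ by $\lambda^{1-2/d}$.

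Next let $f_\lambda=\sqrt\lambda f(\lambda^{1/d}\cdot)$. It has the same mass as $f$, energy $\lambda^{2/d}\kD(f)$, and $\int h(f_\lambda^2)=\int h(\lambda f^2)/\lambda$. Letting $\lambda\to\infty$ shows that $I$ is finite. Let $\varepsilon$ stay in a compact subset of $(0,\nu)$, and let $f$ be almost optimal for $I(\varepsilon)$. By Sobolev's inequality $\int_{f^2>U}h(f^2)\le\varepsilon/2$ for a large constant $U$, so $\int_{f^2\le U}f^4\ge c$. Lemma \ref{lemh} then gives $I(\varepsilon+c'(\lambda-1))\le\lambda^{2/d}I(\varepsilon)$ for $\lambda\in[1,2]$. This proves continuity on $(0,\nu)$.

Finally, scaling gives
\begin{align*}
\varepsilon^{-2/3}I(\varepsilon)&=\inf\{\kD(f):\|f\|_2\le1,\ \textstyle\int h_\varepsilon(f^2)\ge1\}&&(d=3),\\
\varepsilon^{2/d-1}I(\varepsilon)&=\inf\{\kD(f):\|f\|_2^2\le1/\varepsilon,\ \textstyle\int h(f^2)\ge1\}&&(d\ge4).
\end{align*}
The first line tends to $\chi_3$, because $\int|h_\varepsilon(f^2)-af^4|\le C\varepsilon\kD(f)^3$. The second decreases to $\chi_d$, which is positive by Sobolev's inequality, since $h(u)\le Cu^{d/(d-2)}$.
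\end{proof}

Corollary \ref{regimes} follows from Theorem \ref{main} and this lemma. Indeed the optimal $s$ is $o(\zeta_n)$ if $\zeta_n\ll\zeta_n^*$, and is equivalent to $\zeta_n$ if $\zeta_n\gg\zeta_n^*$. For the range in $d=4$, one has $h(u)\le au^2$ with $a=\kappa_{\{0\}}^2/2$, and equality is approached by $\lambda f(\lambda\cdot)$ as $\lambda\to0$. The value of $\chi_4$ then comes from the sharp inequality $\|\nabla f\|_2^2\ge\frac{8\pi}{\sqrt6}\|f\|_4^2$ of \cite{Tal}.

\subsection{Range and its boundary}
Let $w_k=w_k^K$ be the indicator of $\kR_k-K$. We use two facts repeatedly: $w_k=1$ on $S_k-K$, and $q_K(S_{k+1}-x)=1$ whenever $w_{k+1}(x)\ne w_k(x)$. For any weight $g$, formula \eqref{tele} with $Z_k=q_K*(gw_k)$ therefore gives
\begin{equation}\label{weight}
\sum_xg(x)w_k(x)=\sum_{i<k}e_K*g(S_i)+Z_k(S_k)-\fM_k[Z].
\end{equation}
Taking $g=1$, $U_k=\sum_Kc_K\,q_K*w_k^K$ and $M=\fM[U]$, we get $F_k=\nu k+U_k(S_k)-M_k$.

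\begin{lemma}\label{lemvar}
One has $\E[F_n]=\nu n+o(\sqrt{v_n})$, $\Var(F_n)\sim\E[M_n^2]\sim v_n$, and $\|M_n\|_4\le C\sqrt n\log n$.
\end{lemma}
\begin{proof}
Kac's moment formula gives $\|\sum_{i\le k}\varphi(S_i)\|_p\le C_p\sup_y\E_y[\sum_{i\le k}\varphi(S_i)]$ for $\varphi\ge0$. After time reversal, it shows that $\|U_n(S_n)\|_2=O(\sqrt n)$ if $d=3$, that $\|U_n(S_n)\|_2=O(\log n)$ if $d\ge4$, and that $\|M_{k+1}-M_k\|_4=O(\log k)$. By Burkholder's inequality and the definition of $\sigma_d$, it only remains to find $\E[M_n^2]$ when $d=3$.

Let $g(x)=x/|x|^3$, $g(0)=0$, and let $X$ be an independent step. Write $O_2(1)$ for terms bounded in $L^2$, such as $\sum_i\jp{S_i}^{-3}$. By time reversal and the expansion of $G$, the increment $M_{k+1}-M_k$ has the law of
\[
\frac3{2\pi}\,X\cdot\sum_Kc_K\kappa_K\sum_xg(x)w_k^K(x)+O_2(1).
\]
Apply \eqref{weight} to this $g$. With $\Sigma_i=\sum_{j\le i}(\jp{S_j}^{-2}+\jp{S_i-S_j}^{-2})$, one has
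\[
|Z_i(S_i)|\le C\jp{S_i}^{-1}\Sigma_i,\qquad|\nabla Z_i|(S_i)\le C\jp{S_i}^{-2}\Sigma_i.
\]
Since $\|\Sigma_i\|_{10}=O(\log i)$ and $\E\jp{S_i}^{-5}=O(i^{-3/2})$, H\"older's inequality shows that $Z_k(S_k)$ and $\fM_k[Z]$ are $O_2(1)$. Hence $\sum_xg(x)w_k^K(x)=\kappa_K\sum_{i<k}g(S_i)+O_2(1)$.

Now $g_0(x)=x/|x|$ satisfies $(1-P)g_0=g/3+O(\jp x^{-3})$. So $\sum_{i<k}g(S_i)=3\fM_k[g_0]+O_2(1)$ by \eqref{tele}. Moreover $\E|\fM_k[g_0]|^2\sim\frac23\sum_{i<k}\E\jp{S_i}^{-2}\sim2\log k$. Altogether,
\[
\E[(M_{k+1}-M_k)^2]\sim\Big(\frac{3a}\pi\Big)^2\cdot\frac13\cdot18\log k=\frac{54a^2}{\pi^2}\log k.\qedhere
\]
\end{proof}

\subsection{Choice of scales}
Fix $\zeta=\zeta_n$ as in Theorem \ref{main}. It suffices to argue along subsequences, which we extract freely. Let $b_0$ be the minimum of $\zeta^2/v_n$ and of $(\zeta^2/n)^{1/3}$ if $d=3$, or $\zeta^{1-2/d}$ if $d\ge4$. By Lemma \ref{lemI},
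\begin{equation}\label{Jreg}
J_n(\zeta)\asymp b_0\to\infty,\qquad\lim_{\eta\to0}\ \liminf_n\frac{J_n((1-\eta)\zeta)}{J_n(\zeta)}=1.
\end{equation}
In view of Lemma \ref{lemvar}, we may therefore replace $\overline{F_n}$ by $F_n-\nu n$.

Let $b_*=(\log n)^{1/4}$ if $d=3$, let $b_*=n^{1/10}$ if $d\ge4$, and put $b=\max(b_0,b_*)$. Define
\[
R=\sqrt{n/b},\quad\rho=b/R\quad(d=3),\qquad R=b^{1/(d-2)},\quad\rho=1\quad(d\ge4),\qquad\Theta=\rho R^2.
\]
Then $\rho\le1$, $b=\rho R^{d-2}$ and $b\Theta=\rho^2R^d$. Also $\zeta=\max(\sqrt{bv_n},b\Theta)$ if $b=b_0$, and $\zeta=\sqrt{b_0v_n}$ if $b_0<b_*$. We may assume that one of two cases holds.

\medskip\noindent\emph{Case I}: $b\Theta^2/n$ grows faster than every power of $\log n$.

\noindent\emph{Case II}: $b\Theta^2\le n(\log n)^\gamma$ for some fixed $\gamma\ge1$.
\medskip

Let $L=\log\log n$ in Case II with $d=3$, and $L=\log n$ otherwise. Then $L=b^{o(1)}$. We write $x\lesssim y$ if $x\le L^Cy$ for large $n$, with $C$ depending only on $d$. An event is \emph{negligible} if its probability is eventually at most $e^{-Ab}$, for every $A$. We say that $X=o(x_n)$ outside a negligible event if $\{|X|>\eta x_n\}$ is negligible for each $\eta>0$. Set $\delta=b^{-1/(10d^3)}$.

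In Case I, let $r_0=t=\Delta=1$. In Case II, take $\gamma'$ large enough in terms of $\gamma$ and $d$. Choose powers of two $r_0$, $r_1$, and define $t=r_1^2+1$ and $\Delta$, as follows:
\begin{align*}
r_1&\asymp\sqrt n\,(\log n)^{-\gamma'},&r_0&\asymp r_1(\log n)^{-\gamma'},&\Delta&=\sqrt{tbL}&&(d=3),\\
r_0&\asymp(\log n)^{\gamma'},&r_1&=r_0^2,&\Delta&=t&&(d\ge4).
\end{align*}
In all cases $t$ is odd and $\sqrt t\le\Delta\le Rb^{-1/d}$. The $j$-th \emph{block} is the time interval $[jt,(j+1)t)$, and $N=\lfloor n/t\rfloor$.

Let $Q_0$ be the centered cube whose side $\bar R$ is a power of two of order $\sqrt{nbL}$. Denote by $\kQ_r$ the set of its dyadic subcubes of side $r$, and by $r_Q$ the side of $Q$. Put $L_r=\log(2\bar R/r)$. Then $\log N$, $\log b$ and $L_r$ for $r\ge r_0$ are all $O(L)$. If $d\ge4$, then $L_r=O(L)$ for every $r$.

\subsection{Time spent in cubes}
Let $\partial_\Delta Q$ be the set of sites within distance $\Delta$ of both $Q$ and its complement.

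\begin{lemma}\label{occ}
There is an event $\kG$, with negligible complement, on which the following holds. The walk stays in $\frac12Q_0$, and moves by at most $\Delta$ during each block. Every dyadic cube of side $r\ge\delta^2R$ satisfies $\ell(\partial_\Delta Q)\le bLr^2(\Delta/r)^{2/d}$. For every $r$, and every family $\kC$ of $m$ cubes of $\kQ_r$,
\begin{equation}\label{occb}
\ell\big(\textstyle\bigcup\kC\big)\le Cr^2\big(bL\,m^{2/d}+mL_r\big).
\end{equation}
\end{lemma}
\begin{proof}
The first claims follow from \eqref{azuma}, \eqref{khas}, and a union bound over $e^{O(L)}$ events.

Call a family in $\kQ_r$ \emph{thin} if its union $A$ satisfies $\|G*\one_A\|_\infty\le C_0r^2$. There are at most $e^{djL_r}$ families of $j$ cubes, and $O(\log n)$ values of $r$. So by \eqref{khas}, outside a negligible event, every thin family of $j$ cubes has occupation time at most $Cr^2(bL+jL_r)$.

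It suffices to split $\kC$ into $k=\lceil m^{2/d}\rceil$ thin families. Number its cubes so that those lying in any given dyadic cube are consecutive, and sort them by their number modulo $k$. A ball of radius $s\ge r$ meets at most $C(1+\min(m,(s/r)^d)/k)$ cubes of each class. Summing over dyadic $s$, the union $A$ of a class satisfies
\[
G*\one_A\le C\sum_{s\ge r}s^{2-d}r^d\Big(1+\frac{\min(m,(s/r)^d)}k\Big)\le C_0r^2.\qedhere
\]
\end{proof}

Let $\rho_Q=\min(1,\ell(Q^+)/|Q|)$, so that $|\kR_n^+\cap Q|\le C\rho_Q|Q|$. Call $Q$ \emph{dense} if $\rho_Qr_Q^{d-2}\ge L^2$.

\begin{corollary}\label{cor}
The following holds on $\kG$.
\begin{enumerate}
\item[(a)] $\sum_r\max_{Q\in\kQ_r}\rho_Qr^2\lesssim\Theta$.
\item[(b)] Let $r\ge r_0$, or let $d\ge4$. Suppose that $\kC\subset\kQ_r$ consists of cubes with $\rho_Q\ge p$, where $pr^{d-2}\ge L^2/2$. Then, with $\omega_\kC=\sum_{Q\in\kC}\omega_Q$,
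\[
|\kC|\lesssim\Big(\frac b{pr^{d-2}}\Big)^{\frac d{d-2}},\qquad\sum_{k\le n}\omega_\kC(S_k)^2\lesssim\frac{b\Theta}p.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
(a) By \eqref{occb}, $\rho_Qr^2\le C\min\big(r^2,\ r^{4-d}(bL+L_r),\ nr^{2-d}\big)$. If $d\ge4$, use the first bound for $r\le R$ and the second for $r>R$. If $d=3$, use the second for $r\le R$ and the third for $r>R$.

(b) Let $m=|\kC|$. By \eqref{occb}, $mpr^d\le Cr^2L(bm^{2/d}+m)$. The last term is absorbed by the left-hand side, which gives the bound on $m$. By \eqref{occb} again, any $m$ cubes of side $r$ have occupation time $\lesssim b(b/p)^{2/(d-2)}$. This is at most $b\Theta/p$ if $d\ge4$. If $d=3$, its geometric mean with the trivial bound $n+1$ is of order $b\Theta/p$. Finally, on $Q_0$,
\[
\omega_\kC\le C\sum_{|z|\le C\bar R/r}\jp z^{-d}\,\one_{rz+\bigcup\kC}.
\]
The weights sum to $O(L)$, and we conclude by Minkowski's inequality.
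\end{proof}

We sort the dense cubes of side at least $r_0$ into \emph{classes}, according to their side $r$ and to the power of two $p$ with $p\le\rho_Q<2p$. A nonempty class has $pr^{d-2}\lesssim b$, so on $\kG$ there are $O(L^2)$ classes.

\section{Upper bounds}\label{up}

\subsection{A partition adapted to the trajectory}
Call a dyadic cube \emph{heavy} if $\rho_Qr_Q^2>\delta\Theta$. The \emph{leaves} are the maximal dyadic cubes that contain no heavy cube. They form a partition $\kP$ of $Q_0$. Call a dyadic partition \emph{admissible} if it has at most $\delta^{-4d}$ cubes, all of side at least $\delta^2R$. As $\delta^{-4d}\le b^{1/20}$, there are $e^{o(b)}$ admissible partitions.

\begin{lemma}
On $\kG$, the partition $\kP$ is admissible.
\end{lemma}
\begin{proof}
Consider a heavy cube of side $r$. If $d\ge4$, then $r^2>\delta R^2$. If $d=3$, then
\[
\delta\Theta r<\ell(Q^+)\le\min\big(n+1,\ Cr^2(bL+L_r)\big),
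\]
which forces $c\delta R/L\le r\le2R/\delta$. In both cases $r\ge2\delta^2R$, and $p=\delta\Theta/r^2$ satisfies $pr^{d-2}\ge\delta^db$. By Corollary \ref{cor}(b), the number of heavy cubes is $\lesssim\delta^{-3d}$. Each of them has $O(L)$ ancestors. A leaf other than $Q_0$ is a child of a heavy cube or of such an ancestor.
\end{proof}

Let $u$ be the function equal to $\ell(Q)/|Q|$ on each leaf $Q$, and to $0$ outside $Q_0$. Set $H=\int h(u)$.

\subsection{The Gaussian part}
In Case I we put $Y=0$. Now assume Case II. For $k$ in the $j$-th block, let $w'_k$ be the indicator of $\{S_{jt},\dots,S_k\}-K$. Let $Y_j^\circ$ be the increment of $\fM[\sum_Kc_K\,q_K*w']$ over that block. These variables are independent copies of $M_t$. Since $c_{-K}=c_K$, each is an even function of the steps of its block. Define also
\[
\Gamma(z)=\jp z^{1-d}\min(1,r_0/\jp z)\,\one\{|z|\le3n\},\qquad\text{so that}\quad\|\Gamma\|_1\le Cr_0\log n.
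\]

\begin{lemma}\label{gauss}
Assume Case II.
\begin{enumerate}
\item[(a)] There are i.i.d.\ centered variables $Y_j$, each a function of $Y_j^\circ$, with $\|Y_j\|_\infty=o(\sqrt{v_n/b})$ and $N\Var(Y_j)\sim v_n$. Outside a negligible event, $Y:=\sum_{j<N}Y_j=\sum_{j<N}Y_j^\circ+o(\sqrt n)$.
\item[(b)] Let $\bar w_k=\one_{\kR_{jt}^+}$ for $k$ in the $j$-th block. Outside a negligible event, $\sum_{k<n}(\Gamma*\bar w_k(S_k))^2=o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=\one_{\kR_n^+}$. If $d\ge4$, put $D=\|\Gamma\|_1$. If $d=3$, put $D=(\log n)^{\gamma+3}$. In that case \eqref{occb} gives $|\kR_n^+\cap B(y,r)|\le Cr^2(bL+\log n)$ on $\kG$, and hence $\jp\cdot^{-2}*w\le D$. In both cases $\Gamma*w\le D$ on $\kG$.

(a) If $d\ge4$, take $Y_j=Y_j^\circ$, which is bounded by $Ct^2$. If $d=3$, the martingale defining $Y_j^\circ$ has size at most $CtD^2$ on $\kG$. So $\{|Y_j^\circ|>Db\sqrt t\}$ is negligible, and its probability is smaller than any power of $1/\log n$. Let $Y_j$ be $Y_j^\circ\one\{|Y_j^\circ|\le Db\sqrt t\}$ minus its mean. The claims follow from Lemma \ref{lemvar}, since $\log t\sim\log n$ and $\gamma'$ is large.

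(b) Let $G_t=\sum_{k<t}P^k\delta_0$. On $\kG$, the sum is at most $D\sum_{j\le N}X_j$, where $X_j\in[0,tD]$ is the sum of $\min(D,\Gamma*\bar w_k(S_k))$ over the $j$-th block. By \eqref{azuma}, outside a negligible event,
\[
D\sum_jX_j\le D\sum_j\Gamma*G_t*w(S_{jt})+tD^2\sqrt{NbL}.
\]
The last term is $o(n)$.

If $d=3$, the bound $G_t(z)\le C\min(\jp z^{-1},t\jp z^{-3})$ gives $G_t*w\le CD\sqrt t$. The first term is then at most $CnD^2r_0\log n/\sqrt t=o(n)$.

If $d\ge4$, let $\Omega$ be the set of sites within distance $2t$ of a dense cube of side at most $2t$. Summing over scales gives $G_t*w\le CL^3+t\one_\Omega$. By Corollary \ref{cor}(b), $|\Omega|\lesssim t^db^{d/(d-2)}=t^db\Theta$. By \eqref{occb} with $r=1$, every translate of $\Omega$ has occupation time $\lesssim t^db\Theta$. The first term is thus $\lesssim r_0^2(n/t+t^{d+1}b\Theta)$. This is $o(n)$, because $t\ge r_0^4$ and $b\Theta\le n^{1-c}$.
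\end{proof}

The classical estimates for sums of small independent terms apply to $Y$. For fixed $A$, uniformly in $|\lambda|\le A\sqrt{b/v_n}$,
\begin{equation}\label{mgf}
\log\E[e^{\lambda Y}]=(1+o(1))\lambda^2v_n/2.
\end{equation}
If $Y'$ is a sum of $(\alpha+o(1))N$ of the $Y_j$, with $\alpha>0$, then
\begin{equation}\label{cramer}
\log\pp[Y'\ge y]\sim-\frac{y^2}{2\alpha v_n}\qquad\text{for }\sqrt{v_n}\ll y\le A\sqrt{bv_n}.
\end{equation}
A sum of $o(N)$ of them is $o(\sqrt{bv_n})$ outside a negligible event.

\subsection{Decomposition of the deviation}

\begin{proposition}\label{dec}
Outside a negligible event,
\[
F_n-\nu n=-Y-H+o\big(b\Theta+\sqrt{bv_n}\big).
\]
If $b_0<b_*$, then moreover $\pp[|F_n-\nu n+Y|>\eta\zeta]\le e^{-Ab_0}$ for all $\eta,A>0$ and large $n$.
\end{proposition}
\begin{proof}
We define all martingales for a fixed admissible partition $\kP$. We estimate them on the event that $\kG$ holds and that $\kP$ is the set of leaves. The union bound over $\kP$ costs only $e^{o(b)}$. Let $\Pi$ and $\Pi_r$ denote averaging over the cubes of $\kP$ and of $\kQ_r$. Fix $K$, drop it from the notation, and put
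\[
\kU w=q*w-\kappa\,G*\Pi w,\qquad\kU_0w=q*w-\kappa\,G*\Pi_{r_0}w.
\]

\emph{Step 1: an identity.} Apply \eqref{tele} to $Z_k=\kU w_k$. One has $(1-P)Z_i(S_i)=\kappa-\kappa\Pi w_i(S_i)$. A site of the leaf $Q$ that joins $\kR_{i+1}-K$ contributes $1+O(r_Q^{2-d})$ to $(Z_{i+1}-Z_i)(S_{i+1})$. Therefore
\begin{equation}\label{step1}
|\kR_n-K|=\kappa n-\fM_n[\kU w]-\kappa\sum_{i<n}\Pi w_i(S_i)+\mathrm{err},
\end{equation}
where, by Corollary \ref{cor}(a),
\[
|\mathrm{err}|\le C\Big(q*w_n(S_n)+\sum_{Q\in\kP}\rho_Qr_Q^2\Big)\lesssim|\kP|\,\Theta.
\]

\emph{Step 2: the density inside a leaf.} Let $Q$ be a leaf of side $r$, and let $y_k$ be the average of $w_k$ over $Q$. Apply \eqref{tele} to $Z_k=\kU(\one_Q(1-w_k))$, and call $M^Q$ the associated martingale. By \eqref{dipole}, $|Z_k|\le Cr^2$, and the increments of $M^Q$ are at most $Cr\omega_Q(S_k)$. As in Step 1 we get
\[
|Q|y_k=\kappa\sum_{i<k}(1-y_i)\one_Q(S_i)+E_k,\qquad E_k=M_k^Q+O(r^2).
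\]
Set $\alpha_i=\kappa\one_Q(S_i)/|Q|$, $\tilde y_k=y_k-E_k/|Q|$ and $E_Q=\max_{k\le n}|E_k|$. Then
\[
1-\tilde y_{i+1}=(1-\alpha_i)(1-\tilde y_i)+\alpha_iE_i/|Q|,\qquad\tilde y_0=0.
\]
Hence $1-\tilde y_n=\prod_{i<n}(1-\alpha_i)+O(\rho_QE_Q/|Q|)$. The product equals $e^{-\kappa u}+O(1/|Q|)$, where $u=\ell(Q)/|Q|$. Since $\sum_{i<n}\alpha_iy_i=\sum_{i<n}\alpha_i-\tilde y_n$, we obtain
\begin{equation}\label{step2}
\kappa\sum_{i<n}\Pi w_i(S_i)\one_Q(S_i)=|Q|\big(\kappa u-1+e^{-\kappa u}\big)+O(1+\rho_QE_Q).
\end{equation}

We now bound $\sum_Q\rho_QE_Q$. For a leaf that is not dense, the trivial bound $E_Q\le C\ell(Q^+)$ gives $\rho_QE_Q\le CL^2\rho_Qr^2\lesssim\Theta$.

Next consider a family $\kC$ of leaves in the class $(r,p)$. For each $Q\in\kC$, choose a sign $\epsilon_Q$ and an integer $0\le j_Q\le C\log n$, and stop $\epsilon_QM^Q$ when it first reaches $2^{j_Q}$. There are $e^{o(b)}$ choices of $\kC$, signs and integers. By Corollary \ref{cor}(b), the sum of the stopped martingales has size $\lesssim r^2b\Theta/p$. So by \eqref{azuma}, outside a negligible event, each such sum is $\lesssim rb\sqrt{\Theta/p}$ at time $n$. Every $Q$ with $\max_k|M^Q_k|\ge1$ admits a choice for which its stopped value is at least $\frac12\max_k|M^Q_k|$. Since $pr^2\le\delta\Theta$, it follows that
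\[
p\sum_{Q\in\kC}\max_k|M_k^Q|\lesssim|\kP|+b\sqrt{pr^2\Theta}\le|\kP|+\sqrt\delta\,b\Theta.
\]
Summing over classes gives $\sum_Q\rho_QE_Q\lesssim|\kP|\Theta+\sqrt\delta\,b\Theta$. Together with \eqref{incl}, \eqref{step1} and \eqref{step2}, this shows that outside a negligible event
\begin{equation}\label{step2b}
F_n-\nu n=-\sum_Kc_K\fM_n[\kU w^K]-H+o(b\Theta).
\end{equation}

\emph{Step 3: the scales above $r_0$.} Let $0\le w\le\one_{\kR_n^+}$. The expansion of $G$ gives $|\nabla\kU_0w|\le C\,\Gamma*w$ on $\kR_n$. Moreover $(\Pi_{r_0}-\Pi)w$ is the sum of the functions $\one_Q(\Pi_{r_Q/2}-\Pi_{r_Q})w$, over the cubes $Q$ of side larger than $r_0$ that lie in a leaf. Each of these has zero sum and is bounded by $C\rho_Q$. By \eqref{dipole},
\begin{equation}\label{haar}
|\nabla G*(\Pi_{r_0}-\Pi)w|\le C\Phi,\qquad\Phi:=\sum_Q\rho_Qr_Q\,\omega_Q,
\end{equation}
with the sum over the same cubes. Those that are not dense contribute $\lesssim r_0^{3-d}$ to $\Phi$, pointwise. By Corollary \ref{cor}(b), those in the class $(r,p)$ contribute a function whose square, summed along the walk, is $\lesssim pr^2b\Theta$. None of them is heavy, so
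\begin{equation}\label{Phi}
\sum_{k\le n}\Phi(S_k)^2\lesssim nr_0^{6-2d}+\delta b\Theta^2.
\end{equation}
In Case I, $r_0=1$ and $\Gamma*w\le C\log n$. So $\fM[\kU w]$ has size $\lesssim n+\delta b\Theta^2$, and \eqref{azuma} shows that it is $o(b\Theta)$ outside a negligible event. This settles Case I.

\emph{Step 4: Case II.} Write
\[
\kU w_k-q*w'_k=\kU_0(w_k-w'_k)+\kappa G*\big[(\Pi_{r_0}-\Pi)w_k-(\Pi_{r_0}-\Pi_{r_1})w'_k-\Pi_{r_1}w'_k\big].
\]
One has $0\le w_k-w'_k\le\bar w_k$ and $\sum_xw'_k(x)\le Ct$. The bound \eqref{haar} also holds with $\Pi_{r_1}$ in place of $\Pi$, since $r_1\le\delta^2R$. So the gradient at $S_k$ is at most
\[
C\big(\Gamma*\bar w_k(S_k)+\Phi(S_k)+r_1^{3-d}\big).
\]
The incomplete last block of $\fM[q*w']$ has size at most $CtD^2$ if $d=3$, and $Ct^3$ if $d\ge4$, which is $o(n)$. By Lemma \ref{gauss}(b) and \eqref{Phi}, outside a negligible event, the martingale
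\begin{equation}\label{rest}
\sum_Kc_K\fM_n[\kU w^K]-\sum_{j<N}Y_j^\circ
\end{equation}
has size $o(v_n+b\Theta^2)$. The first claim now follows from \eqref{azuma}, \eqref{step2b} and Lemma \ref{gauss}(a).

Finally let $b_0<b_*$, so that Case II holds. Use the fixed partition $\{Q_0\}$ instead of the leaves. In \eqref{step1}, the sum over $i$ is at most $Cn^2/\bar R^d\le C\sqrt n$, and $|\mathrm{err}|\lesssim\Theta$. Both are $o(\sqrt{v_n})$. By Corollary \ref{cor}(a), the bound \eqref{Phi} holds with $1$ in place of $\delta$. Since $b=b_*$, one has $L^Cb\Theta^2=o(v_n)$, so \eqref{rest} has size $o(v_n)$. We conclude by \eqref{azuma}, as $\zeta^2=b_0v_n$.
\end{proof}

\subsection{The cost of a profile}

\begin{proposition}\label{energy}
There is a random nonnegative $\phi\in H^1(\R^d)$, with $\|\phi\|_2^2\le n$, such that the following holds.
\begin{enumerate}
\item[(a)] Fix $A$. Uniformly in $0\le x\le Ab$ and $0\le y\le A\sqrt{bv_n}$,
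\[
\pp[\kD(\phi)\ge x]\le e^{-x+o(b)},\qquad\pp[\kD(\phi)\ge x,\ Y\ge y]\le e^{-x-y^2/(2v_n)+o(b)}.
\]
\item[(b)] Outside a negligible event,
\begin{gather}
\int\min(1,u)\,(\sqrt u-\phi)^2\le\sqrt\delta\,b\Theta,\label{close}\\
\sqrt H\le\Big(\int h(u\wedge\phi^2)\Big)^{1/2}+o(\sqrt{b\Theta}).\label{Hphi}
\end{gather}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tilde\ell=t\big(\frac12\delta_{S_t}+\delta_{S_{2t}}+\dots+\delta_{S_{(N-1)t}}+\frac12\delta_{S_{Nt}}\big)$, and $\mathcal E_t(\psi)=\frac1t\jp{\psi,(1-P^t)\psi}$. For an admissible $\kP$ and $l\in[0,\infty)^\kP$, define
\[
\mathsf E(l)=\min\Big\{\mathcal E_t(\psi):\ \psi\ge0\text{ supported in }Q_0,\ \sum_{z\in Q}\psi(z)^2=l_Q\ \text{ for all }Q\in\kP\Big\}.
\]
On $\kG$, let $\mathsf E^*$ be the value of $\mathsf E$ for the leaves and for $l_Q=\tilde\ell(Q)$, and let $\psi$ be a minimizer. Off $\kG$, put $\mathsf E^*=0$ and $\psi=0$.

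\emph{Step 1: (a) holds with $\mathsf E^*$ in place of $\kD(\phi)$.} Let $\tilde\pp$ have density proportional to $e^{\lambda Y}$, with $\lambda=y/v_n$. By \eqref{mgf}, it suffices to show that $\tilde\pp[\mathsf E^*\ge x]\le e^{-x+o(b)}$. Under $\tilde\pp$, the sequence $(S_{jt})$ is a random walk. Its kernel $\tilde P$ is symmetric because $Y_j$ is even. Since $\|\lambda Y_j\|_\infty\to0$, we have $(1-\eta)P^t\le\tilde P\le2P^t$ entrywise, with $\eta=o(1)$.

Fix $\kP$ and $l$. The function $\mathsf E$ is lower semicontinuous and homogeneous of degree one. It is subadditive, since $\mathcal E_t(\sqrt{\psi_1^2+\psi_2^2})\le\mathcal E_t(\psi_1)+\mathcal E_t(\psi_2)$. So there is $V\in\R^\kP$ with $V\cdot l\ge\mathsf E(l)-1$, and $V\cdot l'\le\mathsf E(l')$ for all $l'$. View $V$ as a function on $Q_0$, and put $V'=(1-\eta)tV$. For $g\ge0$ supported in $Q_0$ with $\|g\|_2=1$, Jensen's inequality gives
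\[
\jp{g,\tilde Pg}\le1-(1-\eta)t\,\mathcal E_t(g)\le1-\jp{V',g^2}\le\jp{e^{-V'},g^2}.
\]
Thus the symmetric matrix $\mathsf T=e^{V'/2}\tilde Pe^{V'/2}$ on $Q_0$, whose entries are nonnegative, has norm at most one. Hence
\[
\tilde\E\big[e^{(1-\eta)\tilde\ell(V)};\ S_{jt}\in Q_0\ \forall j\le N\big]=\jp{\tilde P\delta_0,\mathsf T^{N-1}\one_{Q_0}}\le Ct^{-d/4}\bar R^{d/2}=e^{O(L)}.
\]
So the $\tilde\pp$-probability that the skeleton stays in $Q_0$ and that $(\tilde\ell(Q))_Q=l$ is at most $e^{-(1-\eta)\mathsf E(l)+O(L)}$. There are $e^{o(b)}$ possible pairs $(\kP,l)$, since $\log N=O(L)$. This proves the claim. In particular $\{\mathsf E^*>bL\}$ is negligible.

\emph{Step 2: construction of $\phi$.} Let $\phi_0$ be the function on $\R^d$ whose Fourier transform is that of the lattice function $\psi$, restricted to the ball $|\vartheta|\le1/(L\sqrt t)$. On this ball, the symbol of $(1-P^t)/t$ is $(1+o(1))|\vartheta|^2/(2d)$. On the rest of the torus it is at least $c/(tL^2)$, because $t$ is odd. By Plancherel's formula,
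\[
\|\phi_0\|_2^2\le n,\qquad\kD(\phi_0)\le(1+o(1))\mathsf E^*,\qquad\|\phi_0-\psi\|_{L^2(\R^d)}^2\le CtL^2\,\mathsf E^*.
\]
For the last bound, we also used that $\sum_{z\in\Z^d}|\phi_0(z+s)-\phi_0(z)|^2\le C\kD(\phi_0)$ for $s\in[0,1)^d$. We take $\phi=|\phi_0|$, and (a) follows.

\emph{Step 3: proof of (b).} On $\kG$, one has $|\ell(Q)-\tilde\ell(Q)|\le\ell(\partial_\Delta Q)+4t$. Since $\sqrt t\le\Delta\le Rb^{-1/d}$, Lemma \ref{occ} gives
\[
\sum_{Q\in\kP}r_Q^{-2}|\ell(Q)-\tilde\ell(Q)|\le C\delta^{-4d}\,bL\,(\delta^{-2}b^{-1/d})^{2/d}\le b.
\]
On a leaf $Q$, recall that $\|\psi\|_{L^2(Q)}^2=\tilde\ell(Q)$. Poincar\'e's inequality then yields
\[
\|\sqrt u-\phi\|_{L^2(Q)}\le Cr_Q\|\nabla\phi\|_{L^2(Q)}+\|\phi_0-\psi\|_{L^2(Q)}+|\ell(Q)-\tilde\ell(Q)|^{1/2}.
\]
As $tL^2\le r_Q^2$, we get $\sum_Qr_Q^{-2}\|\sqrt u-\phi\|_{L^2(Q)}^2\le C(\mathsf E^*+b)$. Leaves are not heavy, so $\min(1,u)r_Q^2\le\delta\Theta$ on $Q$. This proves \eqref{close} when $\mathsf E^*\le bL$.

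By Lemma \ref{lemh}, the derivative of $x\mapsto\sqrt{h(x^2)}$ is at most $C\min(1,x)$. So \eqref{Hphi} follows from \eqref{close} and the triangle inequality in $L^2$.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{main}}
If $b_0<b_*$, the second part of Proposition \ref{dec} and \eqref{cramer} give the bound $\exp(-(1-o(1))\zeta^2/(2v_n))$. This suffices, since $J_n(\zeta)\le\zeta^2/(2v_n)$.

Assume now that $b=b_0$. By scaling,
\[
\Lambda_n(s):=n^{1-2/d}I(s/n)=\inf\Big\{\kD(\phi):\ \|\phi\|_2^2\le n,\ \int h(\phi^2)\ge s\Big\}.
\]
Let $1/\eta$ be a large integer, and $\zeta'=(1-3\eta)\zeta$. On $\{F_n-\nu n\le-\zeta\}$, outside a negligible event, Proposition \ref{dec} and \eqref{Hphi} give
\[
Y+H\ge(1-\eta)\zeta,\qquad\int h(\phi^2)\ge\min(H,\zeta)-\eta\zeta.
\]
Let $y$ be the largest multiple of $\eta\zeta$ not exceeding $\min(Y_+,\zeta')$. Then $\kD(\phi)\ge\Lambda_n(\zeta'-y)$, and either $y=0$ or $Y\ge y$. There are at most $1/\eta$ values of $y$. For each of them, Proposition \ref{energy}(a) with $A$ large bounds the probability by $\exp(-J_n(\zeta')+o(b))$; if $y$ or $\Lambda_n(\zeta'-y)$ exceeds the range allowed there, replace it by the end of that range. We let $\eta\to0$ and use \eqref{Jreg}. \qed

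\section{Lower bounds}\label{low}

\subsection{Rescaled profiles}
Define $\mu_n$ by \eqref{mun}, with the present $\rho$ and $R$. Put $\hat u(x)=u(Rx)/\rho$ and $\hat\phi(x)=\phi(Rx)/\sqrt\rho$. Then
\[
H=b\Theta\int h_\rho(\hat u),\qquad\kD(\phi)=b\,\kD(\hat\phi),\qquad\|\hat\phi\|_2^2\le\fm_n:=\frac n{bR^2}.
\]
Since $\rho\le1$, inequality \eqref{close} implies
\begin{equation}\label{close2}
\int\min(1,\hat u)\,(\sqrt{\hat u}-\hat\phi)^2\le\sqrt\delta.
\end{equation}
We may assume that $\rho\to\rho_\infty$ and $\fm_n\to\fm\in(0,\infty]$. Note that $\fm=1$ if $d=3$. Write $\bar h=h_{\rho_\infty}$ and
\[
\Psi(z)=\inf\Big\{\kD(f):\ \|f\|_2^2\le\fm,\ \int\bar h(f^2)\ge z\Big\}.
\]
By Lemma \ref{lemI} and scaling, $\Lambda_n(s)/b\to\Psi(z)$ whenever $s\le\zeta$ and $s/(b\Theta)\to z\in(0,\infty)$.

\begin{lemma}\label{weak}
Uniformly on $\kG$, one has $\|\mu_n-\hat u\,dx\|_*\to0$.
\end{lemma}
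\begin{proof}
Let $r\asymp\delta^{1/4}R$ be a power of two. By \eqref{occb}, a ball of radius $2$ has $\mu_n$-mass $\lesssim1$. So the leaves of side at most $r$ contribute $\lesssim\delta^{1/4}$ to the norm. A larger leaf is a union of cubes of side $r$ that are not heavy, each with $\ell(Q)\le C\sqrt\delta\,\rho|Q|$. These leaves contribute $O(\sqrt\delta)$.
\end{proof}

\begin{lemma}\label{lsc}
Let $f\in C_c^\infty(\R^d)$. Consider a sequence of trajectories in $\kG$ that satisfy \eqref{close2}, with $\kD(\hat\phi)$ bounded. Suppose that $\liminf\mu_n(\varphi)\ge\int\varphi f^2$ for all continuous $\varphi\ge0$ with compact support. Then $\liminf\int h_\rho(\hat u)\ge\int\bar h(f^2)$.
\end{lemma}
\begin{proof}
By Rellich's theorem, we may assume that $\hat\phi\to g$ in $L^2_{\rm loc}$. Let $E_n=\{\hat u>\delta^{1/4}\}$. By \eqref{close2}, $\hat u-g^2\one_{E_n}\to0$ in $L^1_{\rm loc}$. We may also assume that $\one_{E_n}$ converges weakly to some $\iota$ with values in $[0,1]$. Lemma \ref{weak} gives $\iota g^2\ge f^2$, and in particular $g^2\ge f^2$. Restricting first to bounded sets on which $g$ is bounded, we get $\liminf\int h_\rho(\hat u)\ge\int\iota\,\bar h(g^2)$. Since $\bar h(x)/x$ is increasing, $\iota\,\bar h(g^2)\ge\bar h(f^2)$.
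\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}}
By \eqref{Jreg}, it suffices to prove that for every small $\eta>0$ and large $n$,
\begin{equation}\label{goal}
\pp\big[F_n-\nu n\le-(1-C\eta)\zeta\big]\ge\exp\big(-J_n(\zeta)-C\eta b_0\big).
\end{equation}
Let $s$ achieve the minimum in $J_n(\zeta)$, and put $y=\zeta-s$. Both $y^2/v_n$ and $\Lambda_n(s)$ are $O(b_0)$.

Suppose first that $s=o(\zeta)$, as is the case when $b_0<b_*$. Then Case II holds, and $J_n(\zeta)\sim\zeta^2/(2v_n)$. So \eqref{goal} follows from \eqref{cramer} and Proposition \ref{dec}, since $H\ge0$.

Otherwise we may assume that $b=b_0$, $b\Theta\asymp\zeta$ and $s/(b\Theta)\to z>0$.

\emph{Folding.} Choose a nonzero $f\in C_c^\infty$ with
\[
\alpha:=\|f\|_2^2<\fm,\qquad\int\bar h(f^2)\ge z-\eta,\qquad\kD(f)\le\Psi(z)+\eta.
\]
Fix $A$ with $Ab\ge2J_n(\zeta)+b$. By Lemma \ref{lsc} and a diagonal argument, there are $\eta'>0$ and a convex open neighborhood $\mathcal O$ of $\alpha^{-1}f^2dx$, in the space of probability measures, with the following property. For large $n$, suppose that $\kG$ and \eqref{close2} hold, that $\kD(\phi)\le Ab$, and that $\mu_n\ge(\alpha-\eta')\mu'$ for some $\mu'\in\mathcal O$. Then
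\begin{equation}\label{Hlow}
H\ge s-C\eta\zeta.
\end{equation}

Let $X$ be a Brownian motion with covariance $\mathrm{Id}/d$. For all large $\tau$,
\begin{equation}\label{DV}
\inf_{|x|\le1}\pp_x\Big[\frac1\tau\int_0^\tau\delta_{X_r}\,dr\in\mathcal O,\ |X_\tau|<1\Big]>\exp\Big(-\frac\tau\alpha\big(\kD(f)+\eta\big)\Big).
\end{equation}
This is the Donsker--Varadhan lower bound \cite{DV} for paths confined to a large ball, followed by one unit of time to return to the unit ball.

Fix such a $\tau$, and let $T\sim\tau R^2$ be a multiple of $t$. Consider the first $N'=\lfloor\alpha b/\tau\rfloor$ time intervals of length $T$; they end before time $n$, as $\alpha<\fm$. Let $E$ be the event that, on each of them, the rescaled empirical measure of the walk is in $\mathcal O$ and the endpoint has norm less than $R$. Donsker's theorem, \eqref{DV} and the Markov property give
\[
\pp[E]\ge\exp(-\Lambda_n(s)-C\eta b).
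\]
On $E$, the required bound on $\mu_n$ holds by convexity of $\mathcal O$.

\emph{The Gaussian part.} We claim that
\begin{equation}\label{joint}
\pp[E,\ Y\ge y-C\eta\zeta]\ge\exp(-J_n(\zeta)-C\eta b).
\end{equation}
If $\sqrt{bv_n}=o(\zeta)$, then $y=o(\zeta)$, and $Y=o(\zeta)$ outside a negligible event, so the claim is clear. Assume then that $\sqrt{bv_n}\asymp\zeta$. This puts us in Case II, and we may assume that $y/\sqrt{bv_n}\to\hat y$.

If $d\ge4$, then $N'T=O(\zeta)=o(n)$. The blocks before time $N'T$ contribute $o(\zeta)$ to $Y$, outside a negligible event. The later blocks are independent of $E$, and \eqref{cramer} gives \eqref{joint}.

If $d=3$, then $N'T\sim\alpha n$ with $\alpha<1$. One interval contains $T/t\to\infty$ blocks, and the sum of its $Y_j$ has variance equivalent to $\tau v_n/b$. Each $Y_j$ is $o(\sqrt{v_n/b})$. Being even, it is uncorrelated with the displacement of its block. By the invariance principle for triangular arrays, the rescaled path and the normalized sum converge jointly to $X$ and to an independent standard Gaussian variable.

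We can therefore also require, on each interval, that the sum of the $Y_j$ exceeds $\tau y/b$. For $\tau$ large, this multiplies the lower bound in \eqref{DV} by at least $\exp(-\tau(\hat y^2/2+\eta))$. The $N'$ intervals then contribute at least $(\alpha-o(1))y$ to $Y$, at an additional cost of at most $\alpha y^2/(2v_n)+C\eta b$. By \eqref{cramer}, the remaining blocks contribute at least $(1-\alpha)y$, at a cost $(1-\alpha)y^2/(2v_n)+o(b)$. This proves \eqref{joint}.

By Proposition \ref{energy}, the event $\{\kD(\phi)>Ab\}$ and the negligible events have much smaller probability than the right-hand side of \eqref{joint}. So \eqref{goal} follows from \eqref{Hlow}, \eqref{joint} and Proposition \ref{dec}. \qed

\section{Path concentration}\label{secpath}

In the setting of Theorem \ref{path}, one has $b=b_0$, $\zeta=b\Theta$ and $\sqrt{bv_n}=o(\zeta)$. The two definitions of $(\rho,R)$ agree, and $\mathcal M$ is the set of nonnegative minimizers for $\Psi(1)$. Also $\fm<\infty$ or $d\ge5$. The next lemma is an instance of concentration-compactness \cite{Lions}.

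\begin{lemma}\label{cc}
Let $f_n\in H^1$ be nonnegative, with
\[
\limsup\|f_n\|_2^2\le\fm,\qquad\limsup\kD(f_n)\le\Psi(1),\qquad\liminf\int\bar h(f_n^2)\ge1.
\]
Along a subsequence, and after translations, $\bar h(f_n^2)\to\bar h(f^2)$ in $L^1$ for some $f\in\mathcal M$, and $\int\bar h(f^2)=1$.
\end{lemma}
\begin{proof}
No sequence obeying the first two bounds can have $\limsup\int\bar h(f_n^2)>1$. Otherwise the dilation used in Lemma \ref{lemI} would beat $\Psi(1)$.

Consider a sequence $g_n$ that is bounded in energy, and also in $L^2$ if $\fm<\infty$. The contribution to $\int\bar h(g_n^2)$ of the sets $\{|g_n|<\epsilon\}$ and $\{|g_n|>1/\epsilon\}$ is uniformly small with $\epsilon$. This follows from the $L^2$ bound and Sobolev's inequality; it is here that we need $\fm<\infty$ or $d\ge5$. So if $\int\bar h(g_n^2)$ stays away from zero, then so does the volume of $\{|g_n|>\epsilon\}$, for some $\epsilon$. By Lieb's lemma \cite{Lieb}, some translates of $g_n$ then have a nonzero weak limit.

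We may thus assume that $f_n\to f\ne0$, weakly and almost everywhere. Let $g_n=f_n-f$. Up to $o(1)$, the energy, the mass (if $\fm<\infty$) and $\int\bar h(f_n^2)$ split into the contributions of $f$ and of $g_n$. For the last quantity this is the Brezis--Lieb lemma \cite{BL}.

Suppose that $\int\bar h(g_n^2)\not\to0$. Translate $g_n$ so that it converges almost everywhere to some $g$ with $fg\ne0$. Then $\sqrt{f^2+g_n^2}$ obeys the first two bounds of the lemma. By strict superadditivity and Fatou's lemma, $\liminf\int\bar h(f^2+g_n^2)>1$, which is impossible. Hence $\int\bar h(f_n^2)\to\int\bar h(f^2)=1$. So $f\in\mathcal M$, and Scheff\'e's lemma concludes the proof.
\end{proof}

\paragraph{Proof of Theorem \ref{path}.}
Lemma \ref{cc} shows that $\mathcal M\ne\emptyset$. By Theorem \ref{main}, the conditioning event has probability $\exp(-b\Psi(1)+o(b))$. So by Propositions \ref{dec} and \ref{energy}, with conditional probability tending to one, $\kG$ and \eqref{close2} hold, and
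\[
\kD(\hat\phi)\le\Psi(1)+o(1),\qquad\int\bar h(\hat u\wedge\hat\phi^2)\ge1-o(1).
\]
When $d=3$, we replaced $h_\rho$ by $\bar h$ using Lemma \ref{lemh} and the bound on $\|\hat\phi\|_6$.

Take any sequence of such trajectories. By Lemma \ref{cc}, after extraction and translation, both $\bar h(\hat\phi^2)$ and $\bar h(\hat u\wedge\hat\phi^2)$ converge in $L^1$ to $\bar h(f^2)$, with $f\in\mathcal M$. By superadditivity,
\[
|\bar h(x)-\bar h(x')|\ge\bar h(|x-x'|)\ge c\min(|x-x'|,|x-x'|^2).
\]
So $\hat u\wedge\hat\phi^2-f^2$ tends to zero in $L^1(B)$, uniformly over balls $B$ of radius one. The same holds for $(\hat u-\hat\phi^2)_+$, by \eqref{close2} and the uniform bound on $\|\hat\phi\|_{L^2(B)}$. Thus $\|(\hat u-f^2)dx\|_*\to0$, and we conclude with Lemma \ref{weak}. \qed

\section{Proof of Theorem \ref{poly}}\label{secpoly}
Let $F_n=|\partial\kR_n|$. By Jensen's inequality $Z_n(\beta)\ge1$, and for $0<\varepsilon<\nu$,
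\[
Z_n(\beta)\ge e^{\beta\varepsilon n^{1-2/d}}\,\pp[\overline{F_n}\le-\varepsilon n].
\]
Conversely $\overline{F_n}\ge-\nu n-o(n)$. So for any $\eta>0$ and large $n$,
\[
Z_n(\beta)\le e^{\beta\eta n^{1-2/d}}+\sum_{1\le j<\nu/\eta}e^{\beta(j+2)\eta n^{1-2/d}}\,\pp[\overline{F_n}\le-j\eta n].
\]
We apply the last line of Corollary \ref{regimes} and let $\eta\to0$. The limit obtained is positive exactly when $\beta>\inf_\varepsilon I(\varepsilon)/\varepsilon$. \qed

\end{document}
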